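\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\jx}{\langle x\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\title{Self-similar rupture of thin films under van der Waals forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the two-dimensional thin-film equation with an attractive singular pressure. We prove that it has infinitely many smooth radial self-similar solutions that rupture in finite time, and we find the exact asymptotics of their heights and far-field coefficients. We then show that each of these singularities develops from smooth positive data in every smooth bounded domain with no-flux boundary conditions. For the van der Waals pressure, the minimal thickness vanishes like $(T-t)^{1/5}$, the law found numerically in 1999. The proofs rest on an explicit singular steady state about which the regular solutions of a rescaled problem oscillate infinitely often.
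\end{abstract}

\maketitle

{\footnotesize
\noindent{\bf Keywords:} thin-film equation; finite-time rupture; self-similar solution; singular solution; intersection points; infinite multiplicity.

\noindent{\bf 2020 MSC:} 35K35, 35C06, 35B44, 34B15, 76A20.}

\section{Introduction}

The subject of this paper is the fourth-order problem
\begin{equation}\label{P}
\begin{cases}
h_t=\nabla\cdot\big(M(h)\nabla(\Pi(h)-\Delta h)\big) & \text{in }\Omega\times(0,T),\\
\partial_{\mathbf n}h=\partial_{\mathbf n}\Delta h=0 & \text{on }\partial\Omega\times(0,T),
\end{cases}
\end{equation}
where $\Omega\subset\R^2$ is a smooth bounded domain and $h>0$ is the thickness of a viscous film. The mobility $M$ is positive, and the pressure $\Pi(h)$ tends to $+\infty$ as $h\to0$. A solution \emph{ruptures} at time $T$ if $\min h(\cdot,t)\to0$ as $t\to T$.

We construct infinitely many self-similar rupture profiles by comparing regular radial solutions with a singular one. We then prove that every such profile is realized by a solution of \eqref{P}.

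\subsection{Thin films with attractive pressure}
The basic model is
\begin{equation}\label{vdw}
h_t=\nabla\cdot\big(h^3\nabla(h^{-3}-\Delta h)\big).
\end{equation}
It describes a film on a solid substrate, stabilized by surface tension and destabilized by van der Waals attraction \cite{WD}. Zhang and Lister \cite{ZL} and Witelski and Bernoff \cite{WB1,WB2} found numerically that its solutions rupture in a self-similar way, with thickness of order $(T-t)^{1/5}$ on a region of diameter $(T-t)^{2/5}$. They computed discrete families of profiles, which appeared to be infinite. According to \cite{WB2}, the stable way to rupture in two dimensions is at a point, with a radial profile. Equation \eqref{vdw} has since become a standard example of a self-similar singularity \cite{EF}.

This picture raises two questions:
1) do self-similar rupture profiles exist, and are there infinitely many?
2) does self-similar rupture occur for smooth positive data in a bounded container?

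Further numerical and formal results can be found in \cite{DTZFK,CDKTW}. On the rigorous side, Chou and Kwong \cite{CK} gave sufficient conditions for finite-time rupture in one space dimension, and Jiang and Ni \cite{JN} studied radial steady states, both regular and singular. These works do not produce a self-similar solution. We know of no proof that \eqref{vdw} has even one rupture profile, nor of a solution for which the exponent $1/5$ has been established.

\subsection{Our setting: mobility $M$ and pressure $\Pi$}
We assume the following.
\begin{itemize}
\item[(1)] $m>0$ and $0\le n<m+1$.
\item[(2)] $M,\Pi\in C^\infty(0,\infty)$ and $M>0$.
\item[(3)] There is $\theta>0$ such that, for every $j\ge0$ and $0<h\le1$,
\[
\big|(h\partial_h)^j\big(h^{-n}M(h)-1\big)\big|+\big|(h\partial_h)^j\big(h^{m}\Pi(h)-1\big)\big|\le C_jh^\theta .
\]
\end{itemize}
Positive constant factors in $M$ and $\Pi$ can be removed by scaling $x$ and $t$. Put
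\[
a=\frac2{m+1}\in(0,2),\qquad \sigma=4-na\in(2,4],\qquad \omega=a\sqrt m,\qquad A=a^{-a}.
\]
The \emph{canonical equation} is the one with $M=h^n$ and $\Pi=h^{-m}$. The function
\begin{equation}\label{ss}
h_H(x,t)=|t|^{a/\sigma}H\big(|x|/|t|^{1/\sigma}\big),\qquad x\in\R^2,\quad t<0,
\end{equation}
solves it if and only if the profile $H(\rho)$ satisfies
\begin{equation}\label{prof}
\frac1\rho\Big(\rho H^n\big(H^{-m}-H''-\tfrac1\rho H'\big)'\Big)'=\frac1\sigma\,(\rho H'-aH).
\end{equation}
This equation has the singular solution $H_*(\rho)=A\rho^a$, for which $\Delta H_*=H_*^{-m}$. Some cases covered by (1)--(3) are listed below.

\begin{center}
\begin{tabular}{lcccc}
\hline
 & $M$ & $\Pi$ & $a/\sigma$ & $1/\sigma$\\
\hline
van der Waals & $h^3$ & $h^{-3}$ & $1/5$ & $2/5$\\
with gravity & $h^3$ & $h^{-3}+gh$ & $1/5$ & $2/5$\\
with Navier slip & $h^2+bh^3$ & $h^{-3}$ & $1/6$ & $1/3$\\
retarded attraction & $h^3$ & $h^{-4}$ & $1/7$ & $5/14$\\
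\hline
\end{tabular}
\end{center}

\subsection{Contributions and comparison with earlier results}
Write $D=\rho\,\frac{d}{d\rho}$. A \emph{rupture profile} is a positive solution $H$ of \eqref{prof} such that $H(|x|)$ is smooth on $\R^2$ and, for some $A_H>0$,
\begin{equation}\label{far}
D^j\big(\rho^{-a}H-A_H\big)=O(\rho^{-\sigma})\quad\text{as }\rho\to\infty,\quad\text{for every } j\ge0 .
\end{equation}
Our first theorem answers question 1).

\begin{thm}\label{T1}
Assume (1). There are rupture profiles $H_k$, defined for all large integers $k$, and constants $c_1>0$, $c_2\ne0$ such that, as $k\to\infty$,
\[
H_k(0)=(c_1+o(1))\,e^{-k\pi/\sqrt m},\qquad A_{H_k}-A=(-1)^k(c_2+o(1))\,e^{-k\pi/\sqrt m}.
\]
Moreover, $|H_k-H_*|\le CH_k(0)(1+\rho^a)$, and for every $\delta>0$ the number of intersection points of $H_k$ and $H_*$ in $(0,\delta)$ tends to infinity.
\end{thm}

The second theorem answers question 2). It applies to every rupture profile.

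\begin{thm}\label{T2}
Assume (1)--(3). Let $H$ be a rupture profile and let $x_0\in\Omega$. There exist $T,\nu>0$ and a positive solution $h\in C^\infty(\overline\Omega\times[0,T))$ of \eqref{P} such that, near $x_0$,
\[
h(x,t)=h_H(x-x_0,t-T)\Big(1+O\big(|x-x_0|^\nu+(T-t)^{\nu/\sigma}\big)\Big).
\]
Outside any neighborhood of $x_0$, the solution stays between two positive constants.
\end{thm}

\begin{cor}\label{C}
In every smooth bounded planar domain, equation \eqref{vdw} with no-flux conditions has smooth positive solutions that rupture in finite time at one prescribed point $x_0$, with
\[
\min h(\cdot,t)\sim c\,(T-t)^{1/5}\quad(t\to T),\qquad h(x,T)\sim A'|x-x_0|^{1/2}\quad(x\to x_0).
\]
Infinitely many different pairs $(c,A')$ of positive constants occur.
\end{cor}

\begin{rem}
The profiles $H_k$ accumulate at $H_*$. We do not claim that they coincide with those computed in \cite{ZL,WB1,WB2}, and we expect them to be unstable. The existence of the particular profile seen in time-dependent simulations is not proved here. If it exists, Theorem \ref{T2} applies to it as well.
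\end{rem}

\subsection{Methods}
The strategy for Theorem \ref{T1} is taken from do \'O, Shamarova and da Silva \cite{DSS}, who study radial $k$-Hessian equations through a singular solution. They rescale regular solutions with a large central value so that the equation tends to a scale-invariant limit. The regular and singular solutions of the limit equation cross infinitely often, and these crossings yield infinitely many solutions of the original problem. This mechanism goes back to Gelfand \cite{Ge} and Joseph and Lundgren \cite{JL}.

Here the central value $H(0)$ is small and the limit equation is $\Delta Q=Q^{-m}$. In the plane, its regular solution oscillates about $H_*$ for every $m>0$; compare \cite{JN}. Matching arguments of this kind have produced self-similar blow-up for second-order equations \cite{Tr,BQ,Bi,CRS}. Equation \eqref{prof} is quasilinear and of fourth order, and two growing modes must be removed at infinity, so counting intersections is not enough. We track the phase of the oscillation and use the central pressure as a second shooting parameter. The required transversality comes from an exact solution of the linearized equation (Lemma \ref{mellin}).

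Theorem \ref{T2} follows the principle that a self-similar singularity is stable up to finitely many directions; see \cite{CRS,St,LZ} for second-order flows. We need no information on the eigenvalues of the linearized flow. One circle in the resolvent set of a renormalization operator is enough.

\subsection{Structure of the paper}
Section \ref{s2} describes the solutions of \eqref{prof} that are close to $H_*$ near infinity. Section \ref{s3} treats the solutions that are regular at the origin. The two families are matched in Section \ref{s4}, which proves Theorem \ref{T1}. Section \ref{s5} contains the proofs of Theorem \ref{T2} and Corollary \ref{C}.

\section{The singular solution and its perturbations}\label{s2}

\subsection{Standing notation}
In Sections \ref{s2}--\ref{s4} we assume (1). We use the identities $ma=2-a$, $na=4-\sigma<2$ and $mH_*^{-m-1}=\omega^2\rho^{-2}$. In terms of the pressure $P$ and the flux $J$, equation \eqref{prof} reads
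\begin{equation}\label{sys}
H''+\frac{H'}\rho=H^{-m}-P,\qquad P'=\frac{J}{\rho H^n},\qquad J'=\frac\rho\sigma\,(D-a)H .
\end{equation}
We call $U=(H,H',P,J)$ the \emph{data} of a solution. The singular solution has data $U_*=(H_*,H_*',0,0)$.

\subsection{The linearized equation}
Let $(\Phi,\Phi',\hat P,\hat J)$ solve the linearization of \eqref{sys} at $U_*$. Then
\begin{equation}\label{PJ}
\hat P=-\rho^{-2}(D^2+\omega^2)\Phi,\qquad \hat J=-A^n\rho^{2-\sigma}(D-2)(D^2+\omega^2)\Phi,
\end{equation}
and $\hat J'=\frac\rho\sigma(D-a)\Phi$. Equivalently,
\begin{equation}\label{lin}
(D^2+\omega^2)(D-2)(D-\sigma+2)\Phi=-\frac{\rho^\sigma}{\sigma A^n}\,(D-a)\Phi .
\end{equation}
Since $\sigma>2$, the Frobenius method gives solutions
\[
\Phi_+=\rho^{i\omega}\big(1+O(\rho^\sigma)\big),\qquad \Phi_0=-\frac{\rho^2}{4+\omega^2}\big(1+O(\rho^\sigma)\big),
\]
where the brackets are power series in $\rho^\sigma$. By \eqref{PJ}, both have $\hat J(0+)=0$. The value $\hat P(0+)$ is $0$ for $\Phi_+$ and $1$ for $\Phi_0$. Define the three-dimensional real space
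\[
E_0=\{\Re(b\Phi_+)+b_0\Phi_0:\ b\in\mathbb C,\ b_0\in\R\}.
\]

\begin{lem}\label{mellin}
Equation \eqref{lin} has real solutions $\Psi_1,\Psi_2$ with the following properties.
\begin{itemize}
\item[(a)] Every $D^j\Psi_1$ decays faster than any power at infinity, and the flux of $\Psi_1$ satisfies $\hat J(0+)\ne0$.
\item[(b)] $\Psi_2=\Re(b\Phi_+)+b_0\Phi_0$ with $b\ne0$, and there is $\ell\ne0$ such that $D^j(\Psi_2/H_*-\ell)=O(\rho^{-\sigma})$ at infinity for every $j\ge0$.
\end{itemize}
In particular, $E_0$ consists exactly of the real solutions with $\hat J(0+)=0$, and
\begin{equation}\label{trans}
E_0\cap\operatorname{span}\{\Psi_1,\Psi_2\}=\R\Psi_2 .
\end{equation}
\end{lem}

\begin{proof}
Put $\zeta=\rho^\sigma/(\sigma^4A^n)$, $\vartheta=\zeta\frac d{d\zeta}$ and
\[
s_0=\frac a\sigma,\qquad s_1=\frac{i\omega}\sigma,\qquad s_2=-\frac{i\omega}\sigma,\qquad s_3=\frac2\sigma,\qquad s_4=1-\frac2\sigma .
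\]
Then $0<s_0<s_3<1$ and $s_4>0$, and \eqref{lin} becomes $\prod_{j=1}^4(\vartheta-s_j)\Phi=-\zeta(\vartheta-s_0)\Phi$. The functions
\[
g_1(s)=\frac{\prod_{j=1}^4\Gamma(s_j-s)}{\Gamma(1+s_0-s)},\qquad
g_2(s)=\frac{\Gamma(s-s_0)\prod_{j=1}^3\Gamma(s_j-s)}{\Gamma(1-s_4+s)}
\]
both satisfy $\prod_{j=1}^4(s-s_j)\,g(s)=-(s-1-s_0)\,g(s-1)$. By Stirling's formula they decay exponentially in vertical strips. Hence the Mellin--Barnes integrals
\[
\Psi_l=\frac1{2\pi i}\int g_l(s)\,\zeta^s\,ds,\qquad l=1,2,
\]
solve the equation. For $\Psi_1$ the contour is any upward vertical line in $\{\Re s<0\}$. For $\Psi_2$ it is vertical at infinity, with the poles $s_0-\mathbb N_0$ on its left and the poles $s_j+\mathbb N_0$, $j=1,2,3$, on its right. Both functions are real, because $g_l(\bar s)=\overline{g_l(s)}$. All estimates obtained by moving the contours may be differentiated.

(a) Moving the line to the left gives rapid decay, so $\hat J(\infty)=0$. Moving it to the right gives $D^j\Psi_1=O(\zeta^{-\eta})$ at $0$ for every $\eta>0$. Therefore
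\[
\hat J(0+)=-\frac1\sigma\int_0^\infty\rho\,(D-a)\Psi_1\,d\rho=\frac{2+a}\sigma\int_0^\infty\rho\,\Psi_1\,d\rho .
\]
By Mellin inversion, the last integral is a positive multiple of
\[
g_1(-2/\sigma)=\frac{|\Gamma(s_1+2/\sigma)|^2\,\Gamma(4/\sigma)}{\Gamma(1+s_0+2/\sigma)}>0 .
\]
Thus $\Psi_1$ completes $E_0$ to the full solution space, and $E_0$ is the kernel of $\Phi\mapsto\hat J(0+)$.

(b) Moving the contour to the left gives $\Psi_2=c\,\zeta^{s_0}+O(\zeta^{s_0-1})$ at infinity, where
\[
c=\frac{|\Gamma(s_1-s_0)|^2\,\Gamma(s_3-s_0)}{\Gamma(1-s_4+s_0)}>0 .
\]
Moving it to $\Re s=1-\eta$, with $\eta>0$ small, gives $\Psi_2=\sum_{j=1}^3\gamma_j\zeta^{s_j}+O(\zeta^{1-\eta})$ at $0$. By \eqref{PJ} we have $\hat J(0+)=0$, so $\Psi_2\in E_0$. Finally,
\[
\gamma_1=\frac{\Gamma(s_1-s_0)\,\Gamma(s_2-s_1)\,\Gamma(s_3-s_1)}{\Gamma(1-s_4+s_1)}\ne0,
\]
since none of the four arguments is real. Hence $b\neq0$.
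\end{proof}

\subsection{Solutions in a neighborhood of infinity}
From now on, a solution of \eqref{lin} is identified with its data at a radius $\rho_0$, which we fix next.

\begin{pro}\label{outer}
There exist $\rho_0>0$ and an embedded $C^1$ surface $\mc S\subset\R^4$ through $U_*(\rho_0)$, with tangent plane $\operatorname{span}\{\Psi_1,\Psi_2\}$ there, such that the following holds. If $U(\rho_0)\in\mc S$, then the solution of \eqref{sys} exists on $[\rho_0,\infty)$, is positive, and satisfies \eqref{far} and
\[
\sup_{\rho\ge\rho_0}|H/H_*-1|\le C\,|U(\rho_0)-U_*(\rho_0)| .
\]
The coefficient $A_H$ is a $C^1$ function on $\mc S$. Its derivative at $U_*(\rho_0)$ in the direction $\Psi_2$ is $A\ell$.
\end{pro}

\begin{proof}
\emph{Step 1. An equivalent system.} Write $H=H_*e^y$. Then $P=A\rho^{a-2}\varpi$, where $\varpi=a^2e^{-my}-e^y\big((a+Dy)^2+D^2y\big)$, and \eqref{sys} becomes
\[
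e^{-y}(D+na+a-2)\big[e^{ny}(D+a-2)\varpi\big]=\frac{\rho^\sigma}{\sigma A^n}\,Dy .
\]
Define $\xi$ by $\xi^3=27\rho^\sigma/(\sigma^4A^n)$, so that $D=\frac\sigma3\xi\partial_\xi$. In this proof, primes denote $\xi$-derivatives. Dividing by the leading coefficient, we obtain
\begin{equation}\label{yeq}
y''''+e^{-ny}y'=\sum_{I}c_I(y)\,\xi^{|I|-4}\,(y')^{i_1}(y'')^{i_2}(y''')^{i_3}.
\end{equation}
The sum runs over $I=(i_1,i_2,i_3)$ with $|I|:=i_1+2i_2+3i_3\le4$. The $c_I$ are smooth, and $c_{(0,0,0)}(0)=0$. Every monomial with $|I|=4$ is at least quadratic. For $Y=(y',y'',y''')$ this is a system
\[
y'=Y_1,\qquad Y'=\mathsf MY+\mathsf N(\xi,y,Y).
\]
The constant matrix $\mathsf M$ has eigenvalues $-1$ and $e^{\pm i\pi/3}$. Moreover, $\mathsf N(\xi,0,0)=0$, and the linear part of $\mathsf N$ is $O(\xi^{-4})\,y+O(\xi^{-1})\,Y$.

\emph{Step 2. The surface.} Let $\mc B$ be the space of continuous pairs $(y,Y)$ on $[\xi_0,\infty)$ with finite norm $\sup|y|+\sup\xi^2|Y|$. Let $\mathsf P_s,\mathsf P_u$ be the stable and unstable projections of $\mathsf M$, and let $\mathbf e=(1,-1,1)$. The solutions in $\mc B$ are exactly the solutions of
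\begin{align*}
y(\xi)&=y_\infty-\int_\xi^\infty Y_1\,d\eta,\\
Y(\xi)&=c\,e^{-(\xi-\xi_0)}\mathbf e+\int_{\xi_0}^\xi e^{(\xi-\eta)\mathsf M}\mathsf P_s\mathsf N\,d\eta-\int_\xi^\infty e^{(\xi-\eta)\mathsf M}\mathsf P_u\mathsf N\,d\eta,
\end{align*}
with $(y_\infty,c)\in\R^2$. The right-hand side is a $C^1$ map of $\mc B$ into itself, and its derivative at $0$ has norm $O(1/\xi_0)$. Fix $\xi_0$ large and let $\rho_0$ be the corresponding radius.

The implicit function theorem gives a $C^1$ family of solutions parametrized by small $(y_\infty,c)$. Its tangent plane at $0$ is the space of all solutions of the linearized system that lie in $\mc B$. By Lemma \ref{mellin}, this two-dimensional space is spanned by $\Psi_1/H_*$ and $\Psi_2/H_*$. Evaluation at $\xi_0$ is injective on it, by uniqueness for the ODE. So the data of a small part of the family form an embedded surface $\mc S$. The bound on $H/H_*-1$ follows, and so do the claims about $A_H=Ae^{y_\infty}$.

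\emph{Step 3. Decay of derivatives.} We show by induction that $Y^{(j)}=O(\xi^{-4-j})$ for all $j\ge0$. Each $Y^{(j)}$ is bounded, by the equation. Differentiating $j$ times and using the induction hypothesis gives
\[
(Y^{(j)})'=(\mathsf M+\mathsf B_j(\xi))\,Y^{(j)}+O(\xi^{-4-j}),\qquad |\mathsf B_j|\le C|y_\infty|+o(1).
\]
Indeed, $\mathsf B_j$ collects the terms that contain $Y^{(j)}$, and in all other terms each derivative gains at least one power of $\xi$. The constant $C$ does not depend on $j$. For small $|y_\infty|$, the matrix $\mathsf M+\mathsf B_j$ has an exponential dichotomy near infinity. A bounded solution then decays at the rate of the forcing term, which closes the induction. Hence $D^j(y-y_\infty)=O(\xi^{-3})=O(\rho^{-\sigma})$, which is \eqref{far}.
\end{proof}

\section{Regular solutions}\label{s3}

For $\eps>0$ and $p\in\R$, let $U(\rho;\eps,p)$ be the data of the solution of \eqref{sys} with
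\[
H(0)=\eps^a,\qquad H'(0)=0,\qquad P(0)=\eps^ap,\qquad J(0)=0 .
\]
It is obtained near $\rho=0$ by applying the contraction principle to the integrated form of \eqref{sys}, and it depends continuously on $(\eps,p)$. As radial functions on $\R^2$, $H$ and $P$ are $C^2$ solutions of an elliptic system, so they are smooth.

\subsection{The limit equation}
Under the rescaling $H(\rho)=\eps^aQ(\rho/\eps)$, the pressure drops out as $\eps\to0$, and we arrive at
\begin{equation}\label{Q}
Q''+\frac{Q'}\rho=Q^{-m},\qquad Q(0)=1,\quad Q'(0)=0 .
\end{equation}

\begin{lem}\label{limit}
The solution of \eqref{Q} is global and $Q\ge c(1+\rho)^a$. There is $B\in\mathbb C\setminus\{0\}$ such that
\begin{equation}\label{osc}
D^j\big(Q-H_*-\Re(B\rho^{i\omega})\big)=O(\rho^{-a})\quad\text{as }\rho\to\infty,\qquad j=0,1 .
\end{equation}
In particular, $Q-H_*$ and $(D-a)Q$ are bounded, and $Q-H_*$ changes sign infinitely often.
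\end{lem}

\begin{proof}
Since $\rho Q'=\int_0^\rho sQ^{-m}ds$, the function $Q$ is increasing and global, and $\rho Q'\ge\rho^2Q^{-m}/2$. Hence $Q^{m+1}\ge1+(m+1)\rho^2/4$.

With $\tau=\log\rho$, the ratio $W=Q/H_*$ solves
\[
W_{\tau\tau}+2aW_\tau+a^2(W-W^{-m})=0 .
\]
It is bounded below by a positive constant. The energy $\frac12W_\tau^2+a^2\int_1^W(w-w^{-m})\,dw$ has derivative $-2aW_\tau^2$. So the orbit is bounded for $\tau\ge0$ and, by LaSalle's principle, converges to $(1,0)$.

The function $Z=W_\tau+(a+i\omega)(W-1)$ satisfies $Z_\tau=(-a+i\omega)Z+O(|Z|^2)$. It never vanishes, because $W\not\equiv1$. Thus $(\log Z)_\tau=-a+i\omega+O(|Z|)$. This shows first that $Z$ decays exponentially, and then that
\[
Z=c\,e^{(-a+i\omega)\tau}\big(1+O(e^{-a\tau})\big)\quad\text{with } c\ne0 .
\]
Since $W-1=\operatorname{Im}Z/\omega$ and $W_\tau=\Re Z-a(W-1)$, we obtain \eqref{osc}.
\end{proof}

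\subsection{Convergence to the singular solution}
Set $Q_\eps(\rho)=\eps^aQ(\rho/\eps)$, and write $\eps=e^{-\phi/\omega}$. The parameter $\phi$ is the phase of the oscillation.

\begin{pro}\label{inner}
Let $K>0$. For small $\eps$ and $|p|\le K$, the regular solution exists and is positive on $[0,\rho_0]$, and
\begin{equation}\label{V}
|H-Q_\eps|+|D(H-Q_\eps)|\le C\eps^a\rho^2\quad\text{on }[0,\rho_0].
\end{equation}
Moreover, uniformly for $|p|\le K$ as $\eps\to0$,
\begin{equation}\label{data}
U(\rho_0;\eps,p)=U_*(\rho_0)+\eps^a\big(\Re(Be^{i\phi}\Phi_+)+p\,\Phi_0+o(1)\big).
\end{equation}
\end{pro}

\begin{proof}
\emph{Step 1. A linear estimate.} Let $q(\tau)=me^{2\tau}Q(e^\tau)^{-m-1}$. Then $q=O(e^{2\tau})$ at $-\infty$ and $q=\omega^2+O(e^{-a\tau})$ at $+\infty$. By Gronwall's inequality on each half-line, the solution of $v_{\tau\tau}+qv=0$ with $v(\tau')=0$, $v_\tau(\tau')=1$ satisfies
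\[
|v|+|v_\tau|\le C(1+\tau-\tau')\quad\text{for }\tau\ge\tau',
\]
uniformly in $\tau'$. This bound is unchanged if $q$ is translated by $\log\eps$. So, by variation of constants, a radial solution of
\[
\Delta V+mQ_\eps^{-m-1}V=F,\qquad V(0)=V'(0)=0,
\]
obeys
\begin{equation}\label{N}
N(\rho):=\sup_{0<s\le\rho}\frac{|V(s)|+|DV(s)|}{s^2}\le C\sup_{[0,\rho]}|F|,
\end{equation}
with $C$ independent of $\eps$.

\emph{Step 2. Proof of \eqref{V}.} Take $V=H-Q_\eps$, so that
\[
F=-P+H^{-m}-Q_\eps^{-m}+mQ_\eps^{-m-1}V .
\]
Consider the maximal subinterval of $[0,\rho_0]$ on which $N\le\kappa$, where $\kappa$ is a small constant independent of $\eps$. It is nontrivial because $N(0+)=\frac34\eps^a|p|$. Since $Q_\eps\ge c\rho^a$ and $a<2$, on this interval we have $|V|\le Q_\eps/2$ and
\[
|F|\le|P|+C\rho^{-2-a}V^2\le|P|+CN^2 .
\]
Lemma \ref{limit} gives $|(D-a)Q_\eps|\le C\eps^a$. Integrating the last two equations of \eqref{sys}, we get
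\begin{equation}\label{JP}
|J(\rho)|\le C\rho^2\big(\eps^a+N(\rho)\big),\qquad |P(\rho)-\eps^ap|\le C\int_0^\rho s^{1-na}\big(\eps^a+N(s)\big)\,ds .
\end{equation}
The weight $s^{1-na}$ is integrable because $na<2$. For small $\kappa$, the term $CN^2$ can be absorbed in \eqref{N}, and Gronwall's inequality yields $N\le C\eps^a$. This is less than $\kappa$ for small $\eps$, so the interval is all of $[0,\rho_0]$.

\emph{Step 3. Proof of \eqref{data}.} It suffices to consider sequences with $\eps\to0$, $e^{i\phi}\to e^{i\phi_\infty}$ and $p\to p_\infty$. By \eqref{osc}, \eqref{V} and \eqref{JP}, the functions $\eps^{-a}(U-U_*)$ are bounded on compact subsets of $(0,\rho_0]$. There they solve the linearized system up to an error $O(\eps^a)$. A subsequence therefore converges to the data of a solution $\Phi$ of \eqref{lin}. The same estimates give
\[
\Phi=\Re(Be^{i\phi_\infty}\rho^{i\omega})+O(\rho^2),\qquad \hat P=p_\infty+O(\rho^{2-na}),\qquad \hat J=O(\rho^2).
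\]
By Lemma \ref{mellin}, the last relation shows that $\Phi\in E_0$. The first two then force $\Phi=\Re(Be^{i\phi_\infty}\Phi_+)+p_\infty\Phi_0$.
\end{proof}

\section{Rupture profiles obtained from the singular solution}\label{s4}

\begin{proof}[Proof of Theorem \ref{T1}]
Near $U_*(\rho_0)$, write $\mc S=G^{-1}(0)$ for a $C^1$ submersion $G$ with values in $\R^2$. Let $L$ be its derivative at $U_*(\rho_0)$. By Proposition \ref{outer} and \eqref{trans}, the kernel of $L$ on $E_0$ is $\R\Psi_2$.

Multiply $\Psi_2$ by a positive constant so that $|b|=|B|$, and write $b=Be^{i\phi_*}$. With $\eps=e^{-\phi/\omega}$, define
\[
\Lambda(\phi,p)=\eps^{-a}G\big(U(\rho_0;\eps,p)\big),\qquad \Lambda_0(\phi,p)=L\big(\Re(Be^{i\phi}\Phi_+)+p\,\Phi_0\big).
\]
The map $\Lambda$ is continuous. By \eqref{data}, $\Lambda-\Lambda_0\to0$ as $\phi\to\infty$, uniformly for $|p|\le|b_0|+1$.

We have $\Lambda_0(\phi_*,b_0)=L\Psi_2=0$. The partial derivatives of $\Lambda_0$ at this point are $L\Re(ib\Phi_+)$ and $L\Phi_0$. They are linearly independent, because $\Psi_2$, $\Re(ib\Phi_+)$ and $\Phi_0$ form a basis of $E_0$ when $b\neq0$. Since $\Lambda_0(\phi+\pi,-p)=-\Lambda_0(\phi,p)$, all the points
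\[
z_k=\big(\phi_*+k\pi,\,(-1)^kb_0\big)
\]
are nondegenerate zeros of $\Lambda_0$.

For small $\eta>0$, the degree of $\Lambda_0$ on the disc of radius $\eta$ about $z_k$ is $\pm1$, and $|\Lambda_0|$ has a positive lower bound on the boundary that does not depend on $k$. Hence $\Lambda$ vanishes in this disc for all large $k$. Letting $\eta\to0$ slowly, we find zeros $(\phi_k,p_k)=z_k+o(1)$ of $\Lambda$.

The corresponding solution $H_k$ is positive and regular on $[0,\rho_0]$, and its data at $\rho_0$ lie on $\mc S$. By Proposition \ref{outer}, it is a rupture profile. Put $\eps_k=e^{-\phi_k/\omega}$. Since $a/\omega=1/\sqrt m$,
\[
H_k(0)=\eps_k^a=\big(e^{-\phi_*/\sqrt m}+o(1)\big)e^{-k\pi/\sqrt m}.
\]
By \eqref{data}, the data of $H_k$ at $\rho_0$ are $U_*(\rho_0)+(-1)^k\eps_k^a(\Psi_2+o(1))$. Hence
\[
A_{H_k}-A=(-1)^k\eps_k^a\,(A\ell+o(1)).
\]

The bound on $H_k-H_*$ follows from \eqref{V} and Lemma \ref{limit} for $\rho\le\rho_0$, and from Proposition \ref{outer} for $\rho\geq\rho_0$. Finally, \eqref{V} shows that $\eps_k^{-a}(H_k-H_*)(\eps_k\,\cdot)\to Q-H_*$ locally uniformly. The limit changes sign infinitely often, which proves the claim about intersection points.
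\end{proof}

\section{Rupture in a bounded domain}\label{s5}

\subsection{Standing notation and linear estimates}
Assume (1)--(3) and fix a rupture profile $H$. We place the rupture at $(x,t)=(0,0)$ and work with $t<0$. Put
\[
h_0=h_H,\qquad d(x,t)=\big(|x|^2+|t|^{2/\sigma}\big)^{1/2},\qquad \jx=(1+|x|^2)^{1/2}.
\]
By \eqref{far} and the canonical equation,
\begin{equation}\label{symb}
h_0\asymp d^{\,a},\qquad |\nabla^jh_0|\le C_jd^{\,a-j},\qquad |\partial_t\nabla^jh_0|\le C_jd^{\,a-\sigma-j}.
\end{equation}

Let $\mc F(h)$ be the right-hand side of the equation in \eqref{P}, and let $\mc F_0(h)$ be its canonical version. Suppose that $\bar h$ satisfies \eqref{symb} and that $d$ is bounded. Then
\begin{equation}\label{struct}
\bar h^{-1}\mc F\big(\bar h(1+u)\big)=d^{-\sigma}\Big(K_0(x,t,u)\,d^4\Delta^2u+K_1\big(x,t,u,d\nabla u,d^2\nabla^2u,d^3\nabla^3u\big)\Big).
\end{equation}
The functions $K_0,K_1$ and their derivatives in the arguments involving $u$ are bounded as long as these arguments are at most $1/2$ in size. For $\mc F_0$ this holds without any bound on $d$. For $\mc F-\mc F_0$, assumption (3) improves the bounds by a factor $d^{a\theta}$.

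The function $h=\bar h(1+u)$ solves $h_t=\mc F(h)$ if and only if
\begin{equation}\label{ueq}
u_t+\mc Au=E+\mc Q(u).
\end{equation}
Here $E=\bar h^{-1}(\mc F(\bar h)-\bar h_t)$, $\mc Au=\bar h^{-1}\big(\bar h_tu-\mc F'(\bar h)(\bar hu)\big)$, and $\mc Q(u)$ is the Taylor remainder of order two of \eqref{struct}. Let $\mc A_0$ be the operator obtained from $\mc F_0$ and $h_0$. It has the form
\begin{equation}\label{A0}
\mc A_0=h_0^n\Delta^2+\sum_{|\alpha|\le3}b_\alpha\partial^\alpha,\qquad h_0^n\asymp d^{\,4-\sigma},\qquad |\nabla^jb_\alpha|\le C_jd^{\,|\alpha|-\sigma-j}.
\end{equation}

To a point $(x,t)$ with $t<0$ and $r=d(x,t)$ we attach the cylinders
\[
\mc C=B_{r/8}(x)\times(t-r^\sigma,t),\qquad \mc C'=B_{r/4}(x)\times(t-2r^\sigma,t).
\]
On $\mc C'$ we have $d\asymp r$. Write $[f]_{q,\mc C}=(|\mc C|^{-1}\int_{\mc C}|f|^q)^{1/q}$. For $\nu\in(0,1)$, define
\begin{align*}
\|f\|_{\mc Y}&=\sup_{\mc C}\,r^{\sigma-\nu}[f]_{8,\mc C},\\
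\|u\|_{\mc X}&=\|u_t\|_{\mc Y}+\|d^{4-\sigma}\nabla^4u\|_{\mc Y}+\sum_{j\le3}\sup d^{\,j-\nu}|\nabla^ju| .
\end{align*}
A function defined on a smaller set is extended by zero when its $\mc Y$-norm is computed.

We use the $L^q$ theory of parabolic equations \cite{So} with $q=8$. Since $8>6$, the space $W^{4,1}_8$ in two space dimensions controls the sup norms of spatial derivatives up to order three. The interior estimate, rescaled with the help of \eqref{symb} and \eqref{A0}, states that a weak solution of $u_t+\mc A_0u=f$ satisfies
\begin{equation}\label{int}
\sum_{j\le3}r^j\sup_{\mc C}|\nabla^ju|+r^\sigma[u_t]_{8,\mc C}+r^4[\nabla^4u]_{8,\mc C}\le C\big(r^\sigma[f]_{8,\mc C'}+[u]_{2,\mc C'}\big),
\end{equation}
with $C$ independent of the cylinder.

\subsection{The linearized canonical equation}

\begin{pro}\label{inverse}
For all $\nu\in(0,1)$ outside a countable set, there is a bounded linear operator $\mc G:\mc Y\to\mc X$ such that $u=\mc Gf$ solves $u_t+\mc A_0u=f$ in $\R^2\times(-\infty,0)$.
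\end{pro}

\begin{proof}
\emph{Step 1. One time step.} Let $\mc H=L^2(\R^2,\jx^{-4}dx)$, with norm $\|\cdot\|$. On $I=[-1,-\frac12]$ we have $d\asymp\jx$. Integrate by parts in \eqref{A0} and estimate first derivatives by interpolation on dyadic annuli. This shows that the form $\langle\mc A_0u,v\rangle_{\mc H}$ is bounded on $\{u\in\mc H:\jx^{2-\sigma/2}\nabla^2u\in\mc H\}$ and satisfies G\aa rding's inequality
\begin{equation}\label{gard}
\langle\mc A_0u,u\rangle_{\mc H}\ge c\,\|\jx^{2-\sigma/2}\nabla^2u\|^2-C\,\|\jx^{-\sigma/2}u\|^2 .
\end{equation}
By Lions' theorem \cite[Ch.~3]{LM}, for $u(-1)\in\mc H$ and $f\in L^2(I;\mc H)$ there is a unique variational solution $u\in C(I;\mc H)$, and
\begin{equation}\label{step}
\sup_I\|u(t)\|\le C\big(\|u(-1)\|+\|f\|_{L^2(I;\mc H)}\big).
\end{equation}
Moreover, $\|f\|_{L^2(I;\mc H)}\le C\|f\|_{\mc Y}$. Indeed, a dyadic annulus of radius $R\ge1$ contributes at most $CR^{2\nu-2-\sigma}\|f\|^2_{\mc Y}$ to the squared norm.

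\emph{Step 2. The renormalization operator.} Put $\lambda=2^{-1/\sigma}$. For $\varphi\in\mc H$, let $u$ be the solution with $f=0$ and $u(-1)=\varphi$, and set $(\mc T\varphi)(x)=u(\lambda x,-\frac12)$. We claim that the essential norm of $\mc T$ is at most $\lambda$.

Let $\varphi_j\rightharpoonup0$ with $\|\varphi_j\|\le1$, and let $u_j$ be the corresponding solutions. For each $t>-1$ we have $u_j(t)\rightharpoonup0$, and interior regularity upgrades this to locally uniform convergence. Together with \eqref{step}, this gives $\|\jx^{-\sigma/2}u_j(t)\|\to0$ boundedly. By \eqref{gard},
\[
\|u_j(-\tfrac12)\|^2\le1+C\int_I\|\jx^{-\sigma/2}u_j(t)\|^2dt=1+o(1).
\]
Using the local convergence once more, we get
\[
\|\mc T\varphi_j\|^2=\lambda^2\int\frac{u_j(x,-\frac12)^2}{(\lambda^2+|x|^2)^2}\,dx=\lambda^2\|u_j(-\tfrac12)\|^2+o(1)\le\lambda^2+o(1).
\]
This proves the claim.

The spectrum of $\mc T$ in $\{|z|>\lambda\}$ therefore consists of isolated eigenvalues. So the circle $|z|=\lambda^\nu$ lies in the resolvent set for all but countably many $\nu\in(0,1)$. Fix such a $\nu$, and let $\mc P_-$ and $\mc P_+$ be the spectral projections for the inside and the outside of the circle.

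\emph{Step 3. Construction of $u$.} By self-similarity, $u$ solves the equation if and only if each $u_k(x,t)=u(\lambda^kx,2^{-k}t)$ solves it with right-hand side $f_k(x,t)=2^{-k}f(\lambda^kx,2^{-k}t)$. Note that $\|f_k\|_{\mc Y}=\lambda^{k\nu}\|f\|_{\mc Y}$.

Solve for $u_k$ on $I$ with $u_k(-1)=\varphi_k$, for $k\in\mathbb Z$. The pieces fit together continuously in time exactly when
\[
\varphi_{k+1}=\mc T\varphi_k+g_k .
\]
Here $g_k$ is the rescaled final value of the solution with zero initial value and right-hand side $f_k$. By Step 1, $\|g_k\|\le C\lambda^{k\nu}\|f\|_{\mc Y}$. The recursion is solved by
\[
\varphi_k=\sum_{j<k}\mc T^{k-1-j}\mc P_-g_j-\sum_{j\ge k}\mc T^{k-1-j}\mc P_+g_j ,
\]
where negative powers of $\mc T$ are taken on the range of $\mc P_+$. The spectral gap gives $\|\varphi_k\|\le C\lambda^{k\nu}\|f\|_{\mc Y}$.

We obtain a weak solution $u$ on $\R^2\times(-\infty,0)$ that is linear in $f$. Scaling \eqref{step} back gives
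\[
\int_{\R^2}u(x,t)^2\,d(x,t)^{-4}\,dx\le C\,|t|^{-2(1-\nu)/\sigma}\|f\|_{\mc Y}^2\qquad(t<0).
\]
Since $2(1-\nu)/\sigma<1$, the right-hand side is integrable at $t=0$. Averaging over a cylinder $\mc C'$ of size $r$, we find $[u]_{2,\mc C'}\le Cr^\nu\|f\|_{\mc Y}$. Now \eqref{int} yields $\|u\|_{\mc X}\le C\|f\|_{\mc Y}$.
\end{proof}

\subsection{Proofs of Theorem \ref{T2} and Corollary \ref{C}}

\begin{proof}[Proof of Theorem \ref{T2}]
Fix $\nu<\min\{1,a\theta\}$ as in Proposition \ref{inverse}. Let $\chi$ be a smooth cutoff with $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $r_0>0$ with $\overline B_{16r_0}\subset\Omega$, put $\chi_j(x)=\chi(|x|/(2^jr_0))$. We work on $\Omega\times(-\delta,0)$, where $\delta\le r_0^\sigma$, with the background
\[
\bar h=\chi_3h_0+1-\chi_3 .
\]
It satisfies \eqref{symb} with constants depending on $r_0$. It equals $h_0$ on $B_{8r_0}$ and equals $1$ near $\partial\Omega$. Let $\mc A$, $E$, $\mc Q$ be as in \eqref{ueq}.

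\emph{Step 1. An approximate right inverse.} The operator $\mc A'=(1-\chi_{-1})\mc A+\chi_{-1}\Delta^2$ is uniformly elliptic, has bounded and uniformly continuous coefficients, and equals $\mc A$ for $|x|\ge r_0$. By \cite{So}, for $g\in L^8$ the problem
\[
v_t+\mc A'v=g,\qquad \partial_{\mathbf n}v=\partial_{\mathbf n}\Delta v=0\ \text{ on }\partial\Omega,\qquad v(-\delta)=0
\]
has a unique solution $v=\mc G'g\in W^{4,1}_8$. Its norm and the sup norms of $\nabla^jv$, $j\le3$, are at most $C(r_0)\|g\|_{L^8}$. The constant does not depend on $\delta$, as one sees by extending $g$ by zero to $(-r_0^\sigma,0)$.

For $f\in\mc Y$ on $\Omega\times(-\delta,0)$, define
\[
v_1=\mc G(\chi_1f),\qquad v_2=\mc G'\big((1-\chi_1)f\big),\qquad \mc Kf=\chi_2v_1+(1-\chi_0)v_2 .
\]
Then $\|\mc Kf\|_{\mc X}\le C(r_0)\|f\|_{\mc Y}$, and $\mc Kf$ satisfies the boundary conditions. Moreover, $(\partial_t+\mc A)\mc Kf=f+\mc Rf$ on $\Omega\times(-\delta,0)$, where
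\[
\mc Rf=\chi_2(\mc A-\mc A_0)v_1+[\mc A,\chi_2]v_1-[\mc A',\chi_0]v_2 .
\]

By \eqref{struct} for $\mc F-\mc F_0$, the first term has $\mc Y$-norm at most $Cr_0^{a\theta}\|f\|_{\mc Y}$, with $C$ independent of $r_0$. The two commutators have order three and are supported in $\{|x|\ge r_0\}$. They are therefore bounded pointwise by $C(r_0)\|f\|_{\mc Y}$. As the time interval has length $\delta$, their $\mc Y$-norms are at most $C(r_0)\delta^{1/8}\|f\|_{\mc Y}$. Choosing first $r_0$ and then $\delta$ small, we get $\|\mc R\|\le1/4$.

\emph{Step 2. The fixed point.} Since $h_0$ solves the canonical equation, $|E|\le Cd^{\,a\theta-\sigma}$ on $\Omega\times(-\delta,0)$. Hence
\[
\|E\|_{\mc Y}\le C\sup_{0<r\le C}r^{a\theta-\nu}\min\{1,\delta r^{-\sigma}\}^{1/8}\longrightarrow0\qquad\text{as }\delta\to0 .
\]
The function $d$ is bounded on this set. So \eqref{struct} gives, for $u,v$ small in $\mc X$,
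\[
\|\mc Q(u)-\mc Q(v)\|_{\mc Y}\le C\big(\|u\|_{\mc X}+\|v\|_{\mc X}\big)\|u-v\|_{\mc X},
\]
with $C$ independent of $\delta$.

Choose $\eta>0$ so small that, on the ball $\|f\|_{\mc Y}\le\eta$, we have $d^j|\nabla^j\mc Kf|\le1/2$ for $j\le3$ and the map $\mc Q\circ\mc K$ is $\frac14$-Lipschitz. Then decrease $\delta$ so that $\|E\|_{\mc Y}\le\eta/2$. The map
\[
f\longmapsto E+\mc Q(\mc Kf)-\mc Rf
\]
is a contraction of this ball. If $f$ is its fixed point, then $u=\mc Kf$ solves \eqref{ueq}, with $|u|\le\min\{1/2,\,Cd^{\,\nu}\}$.

Thus $h=\bar h(1+u)$ is a positive strong solution of \eqref{P} on $\Omega\times(-\delta,0)$. On compact time intervals the equation is uniformly parabolic, so parabolic regularity shows that $h$ is smooth on $\overline\Omega\times(-\delta,0)$. We take $t=-\delta/2$ as the initial time and set $T=\delta/2$. The asserted bounds follow from the form of $\bar h$ and the estimate for $u$.
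\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Apply Theorem \ref{T2} with $n=m=3$ to the profiles $H_k$, and keep the notation of its proof. Since $h\asymp d^{\,1/2}$, the minimum of $h(\cdot,t)$ is attained where $d\le C|t|^{2/5}$. In that region $u\to0$ uniformly, so $c=\min H_k>0$. Away from the origin, $u$ is H\"older continuous up to $t=0$, and $h_0(x,0)=A_{H_k}|x|^{1/2}$. Hence $A'=A_{H_k}$. These numbers take infinitely many values by Theorem \ref{T1}.
\end{proof}

\subsection*{Open problems}
The following questions are left open.
\begin{itemize}
\item[(i)] Prove the existence and stability of the profile observed in the simulations of \cite{ZL,WB2}.
\item[(ii)] Determine the number of unstable directions of $H_k$.
\item[(iii)] Construct profiles for line rupture, that is, for \eqref{vdw} in one space dimension. There the equation $H''=H^{-3}$ has no solution of the form $A|x|^{1/2}$, so the present method does not apply.
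\end{itemize}

\end{document}
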